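# Link groups and the undecidability of unlinking

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a link map of two $n$-spheres in $\mathbb R^{n+1}$ can be unlinked, for any $n\ge4$. The same holds in every target $N\times\mathbb R$, for infinitely many other dimension combinations, and for a 3-sphere and a surface in $\mathbb R^4$. The tool is a new link homotopy invariant, a group $\Pi(f)$ built from framed coincidence classes. For suitable satellite link maps it recovers the fundamental group of the double branched cover of an arbitrary companion knot. These link maps are invisible to the linking obstructions $\widetilde\omega_\pm$ and to the entire Taylor tower of manifold calculus.

## 1. Introduction

In what follows $M_1,M_2$ are closed connected smooth manifolds of dimensions $m_1,m_2$, and $N$ is a connected smooth $n$-manifold without boundary. A *link map*
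$$f=f_1\amalg f_2:\ M_1\amalg M_2\longrightarrow N\times\mathbb R$$
consists of two maps with disjoint images, and a *link homotopy* is a homotopy through link maps. As in Koschorke [K], we call $f$ *unlinkable* if some link homotopy puts the two images on opposite sides of a level $N\times\{c\}$.

**Question.** Can one decide whether $f$ is unlinkable? Can one do so at least for two spheres in Euclidean space?

There are many positive results. Koschorke [K], building on Hatcher and Quinn [HQ], defined coincidence obstructions $\widetilde\omega_\pm(f)$ in all dimensions. He showed that for stably parallelizable manifolds they settle the matter when $m_1+1,\,m_2\le 2n-m_1-m_2-2$. For spheres in $\mathbb R^{n+1}$, the generalized linking number is a complete invariant when $2(m_1+m_2)\le 3n-2$ and $m_1,m_2<n$ (Habegger and Kaiser [HK]). Complete classifications are also known for two spheres of any dimensions in $\mathbb R^3$ (Kaiser [Ka]) and for two 2-spheres in $S^4$ (Schneiderman and Teichner [ST]). Classical links can be compared algorithmically (Habegger and Lin [HL]). Koschorke and Rolfsen [KR] related link maps of arbitrary dimensions to stable homotopy theory, and manifold calculus arranges the higher linking invariants in a tower [Mu], [MV].

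These results agree with the purpose for which Milnor [M] introduced link homotopy: it forgets knotting. In codimension at least two, even link concordance implies link homotopy for spheres [Me], [BPT]. Moreover, for spheres of dimension at least two in Euclidean space, neither the components nor the target have a fundamental group in which to encode an unsolvable problem. Nevertheless the answer to our question is negative.

**Theorem 1.1.** *Let $n\ge4$. No algorithm decides whether a given PL link map $S^n\amalg S^n\to\mathbb R^{n+1}$ is unlinkable.*

*The same is true with $\mathbb R^{n+1}$ replaced by any $N\times\mathbb R$, and the spheres by any fixed stably parallelizable $n$-manifolds $M_1,M_2$.*

PL maps are given by rational subdivisions and rational vertex images. All our examples lie in one coordinate cube of the target. Theorem 4.2 covers infinitely many further pairs $(m_1,m_2)$.

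The reason is that link homotopy of spheres does not always forget knots. To a knot with tubular neighbourhood $\tau:D^2\times S^{n-1}\hookrightarrow S^{n+1}$, $n\ge4$, we associate a satellite link map $f^\tau:S^n\amalg S^n\to\mathbb R^{n+1}$. Let $\Sigma_\tau$ be the double branched cover of the knot.

**Theorem 1.2.**

1. *The link homotopy class of $f^\tau$ determines $\pi_1(\Sigma_\tau)$.*
2. *If $\Sigma_\tau$ is a homotopy sphere, then $f^\tau$ is unlinkable.*
3. *For every $\tau$, the image of $f^\tau$ in the limit of the Taylor tower lies in the path component of the trivial link map. In particular $\widetilde\omega_\pm(f^\tau)=0$.*

If one component is allowed to vary, we can go down to four-space.

**Theorem 1.3.** *No algorithm decides, given a closed connected surface $F$ and a PL link map $S^3\amalg F\to\mathbb R^4$, whether the link map is unlinkable. The same holds in every $N^3\times\mathbb R$.*

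The idea is to wrap $f_1$ around the boundary of a knotted tube which contains $f_2$. Distant parts of $f_2$ then cannot cross each other without meeting $f_1$. For $f_1$ to be a sphere, the meridian of the tube must have finite order in the complement of $f_2$. It must also remain nontrivial under all link homotopies. We achieve both by letting it have linking number $\eta\in\pi_1^S$ with $f_2$.

Section 2 turns this idea into a group $\Pi(f)$. It is modelled on Milnor's link group, and its relations are dictated by Nielsen decompositions of coincidence classes as in [K]. Section 3 computes it for satellites. Sections 4 and 5 contain the undecidability proofs.

A component of codimension one was already known to create some rigidity. Sayakhova found link maps $S^1\amalg S^1\amalg S^2\to S^3$ which are link concordant but not link homotopic (see [Me, §1]). For *embedded* knots up to isotopy, undecidability is due to Nabutovsky and Weinberger [NW]; see also [GGS]. Like them we start from Novikov's groups, and we realize groups by the methods of Kervaire [Ke] and Simon [Si].

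We make no claim about decidability for $S^3\amalg S^3\to\mathbb R^4$, or for two spheres one of which has codimension at least two. In the latter case our invariant is trivial (Proposition 2.7).

## 2. The link group $\Pi$

In this section $Z$ is an oriented simply connected smooth $(n+1)$-manifold without boundary, $n\ge3$, and $f:M_1\amalg M_2\to Z$ is a link map. We assume that $M_1$ and $M_2$ are stably framed and put
$$C:=\Omega^{fr}_{m_1-n},\qquad \Lambda:=\Omega^{fr}_{m_2-n+1}.$$
There is also a *mod 2 case*, used only in Section 5. There $M_2$ is any closed connected $(n-1)$-manifold and $\Lambda:=\mathbb Z_2$.

Let $u:I^j\to Z$ be a map such that $u(\partial I^j)$ misses $f_i(M_i)$. Generically the coincidence locus $\{(x,s)\mid f_i(x)=u(s)\}$ is a closed submanifold of $M_i\times I^j$. Its normal bundle is pulled back from $u^*TZ$, which the orientation trivializes uniquely up to homotopy. We obtain a class
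$$\omega(f_i,u)\in\Omega^{fr}_{m_i+j-n-1}.$$
It is additive under concatenation of cubes, and invariant under homotopies of $f_i$ and $u$ which preserve the boundary condition. In the mod 2 case, $\omega(f_2,u)$ for $j=2$ is the number of coincidence points mod 2.

We consider only link maps with the following property:
$$f_2\text{ is nullhomotopic in }Z-\{z\}\text{ for some }z\in f_1(M_1).\tag{2.1}$$
By isotopy extension, $z$ may be replaced by any point in the same component of $Z-f_2(M_2)$. Hence (2.1) is invariant under link homotopy.

**Definition 2.2.** A *splitting* for $f$ is a pair $(X,Y)$ of connected open sets such that
$$X\cup Y=Z,\qquad X\cap f_2(M_2)=\emptyset,\qquad Y\cap f_1(M_1)=\emptyset .$$

Thus $f_1$ maps into $X$ and $f_2$ into $Y$. The set $E:=X\cap Y$ is nonempty, and it is connected by the Mayer–Vietoris sequence.

Let $K_i\supset f_i(M_i)$ be disjoint compact connected sets. Let $X$ be the component of $Z-K_2$ containing $K_1$, and $Y$ the component of $Z-K_1$ containing $K_2$. The union of $K_2$ with any other component of $Z-K_2$ is connected and misses $K_1$, so it lies in $Y$. Thus $(X,Y)$ is a splitting. For $K_i=f_i(M_i)$ we get the *maximal* splitting, which contains all others.

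Fix a splitting and a base point $z_0\in E$. Each component of $f$ defines a function on $\pi_1(X)=\pi_1(X,z_0)$.

First, span a loop $\gamma$ in $X$ by a disc $u$ in $Z$ and put $\lambda(\gamma):=\omega(f_2,u)$. By (2.1) and general position, $\omega(f_2,u)=0$ whenever $u(\partial I^2)=\{z_0\}$. So we get a well-defined *linking homomorphism*
$$\lambda:\pi_1(X)\to\Lambda .$$

Second, join $z_0$ to a point $f_1(x_0)$ by a path in $X$. This determines a subgroup $J:=f_{1*}\pi_1(M_1)$ of $\pi_1(X)$. Given a coincidence point $(x,s)$ of $f_1$ with $\gamma$, follow $\gamma$ up to time $s$, then the image of a path in $M_1$ from $x$ to $x_0$, and then return to $z_0$. This labels $(x,s)$ by a coset in $\pi_1(X)/J$. Sorting the coincidence locus by labels refines $\omega(f_1,\gamma)$ to
$$d:\pi_1(X)\to C[\pi_1(X)/J],\qquad d(\gamma\gamma')=d(\gamma)+\gamma\, d(\gamma').$$
Here $C[S]$ denotes the group of finite formal sums of elements of $S$ with coefficients in $C$. The derivation $d$ vanishes on loops in $E$. Both $\lambda$ and $d$ are natural under enlargement of the splitting.

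Now form the free product $\Gamma:=\pi_1(X)*\Lambda$, and extend $\lambda$ to a retraction $\lambda:\Gamma\to\Lambda\subset\Gamma$. For a homomorphism $\rho:\Gamma\to G$, let
$$d_\rho:\Gamma\to C[G/\rho(J)]$$
be the derivation which equals $\rho_*\circ d$ on $\pi_1(X)$ and vanishes on $\Lambda$.

**Definition 2.3.** The homomorphism $\rho$ is *admissible* if, for all $w\in\Gamma$,
$$d_\rho(w)=0\quad\Longrightarrow\quad\rho(w)=\rho(\lambda(w)).$$
The *link group* $\Pi(f)$ is the quotient of $\Gamma$ by the intersection of the kernels of all admissible homomorphisms.

A different path from $z_0$ to $f_1(x_0)$ changes $d_\rho$ only by an isomorphism of $G$-modules, so it does not affect admissibility.

The projection $q:\Gamma\to\Pi(f)$ is itself admissible. Indeed, $d_q(w)=0$ implies $d_\rho(w)=0$ for every admissible $\rho$, so $w\lambda(w)^{-1}$ lies in all the kernels. Since $\lambda$ is admissible too, $\Lambda$ is a retract of $\Pi(f)$.

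**Theorem 2.4.** *Up to isomorphism, the diagram $\Lambda\to\Pi(f)\to\Lambda$ depends only on the link homotopy class of $f$.*

*Proof.* Let $(X,Y)\subset(X',Y')$ be two splittings with the same base point, and let $i:\Gamma\to\Gamma'$ be the induced homomorphism. We claim that $\rho'\mapsto\rho'\circ i$ is a bijection between admissible homomorphisms into any group $G$.

By naturality, $\rho'\circ i$ is admissible if $\rho'$ is. Put $E':=X'\cap Y$. This set is connected, because $(X',Y)$ is a splitting. We have $X'=X\cup E'$ and $X\cap E'=E$, so van Kampen's theorem gives
$$\pi_1(X')=\pi_1(X)*_{\pi_1(E)}\pi_1(E').$$
The derivation $d'$ vanishes on $\pi_1(E')$. Hence an admissible $\rho'$ agrees with $\rho'\lambda'$ on $\pi_1(E')$, and it is determined by $\rho'\circ i$.

Conversely, let $\rho:\Gamma\to G$ be admissible. It agrees with $\rho\lambda$ on $\pi_1(E)$. So it has an extension $\rho'$ to $\Gamma'$ which equals $\rho\lambda'$ on $\pi_1(E')$. Consider the homomorphism
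$$\Phi=(d_\rho,\rho,\lambda):\ \Gamma\longrightarrow\bigl(C[G/\rho(J)]\rtimes G\bigr)\times\Lambda ,$$
and its analogue $\Phi'$ for $\rho'$, which has the same target. Admissibility is a condition on the image of $\Phi$: every element of the form $(0,g,a)$ in it must satisfy $g=\rho(a)$. Now $\Phi'\circ i=\Phi$, and $\Phi'(\epsilon)=\Phi(\lambda'(\epsilon))$ for $\epsilon\in\pi_1(E')$. Therefore $\Phi$ and $\Phi'$ have the same image, and $\rho'$ is admissible. This proves the claim.

It follows that $i$ induces an isomorphism of link groups, compatible with the maps from and to $\Lambda$. So we may always pass to the maximal splitting. Moving the base point along a path in $E$ changes nothing either, since such a path misses both components. Thus $\Pi(f)$ is independent of all choices.

Finally, choose the sets $K_i$ above to be neighbourhoods of $f_i(M_i)$. If $\hat f$ is close to $f$, then $\hat f_i$ is homotopic to $f_i$ within $K_i$. So $f$ and $\hat f$ have a common splitting with the same $J$, $d$ and $\lambda$. Hence the link group is locally constant along a link homotopy. ∎

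**Corollary 2.5.** *If $Z=N\times\mathbb R$ and $f$ is unlinkable, then $\Pi(f)=\Lambda$.*

*Proof.* When a level separates the components, two overlapping half-spaces form a splitting with $\pi_1(X)=1$. ∎

All our computations rest on the next lemma.

**Lemma 2.6.** *Suppose that $f$ has a splitting with $J=1$. Put $G:=\pi_1(X)$. Assume that $\lambda$ is injective on a finite subgroup $H\subset G$, and that for some nonzero $c\in C$*
$$d(g)=(1-g)\,\nu\quad\text{for all }g\in G,\qquad\text{where }\ \nu:=\sum_{h\in H}c\cdot h .$$
*Then $\Pi(f)=G*_H\Lambda$.*

*Proof.* Since $d$ vanishes on $H$, every admissible homomorphism factors through the projection $\rho:\Gamma\to G*_H\Lambda$. It remains to see that $\rho$ is admissible.

Both $d_\rho$ and $\lambda$ descend to $G*_H\Lambda$. An element outside $\Lambda$ can be written as
$$w=a_0g_1a_1\cdots g_ra_r,\qquad r\ge1,$$
with $g_i\in G-H$, $a_i\in\Lambda$, and $a_1,\dots,a_{r-1}\notin\lambda(H)$. Then
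$$d_\rho(w)=\sum_{i=1}^r a_0g_1\cdots a_{i-1}(1-g_i)\,\nu .$$
The $2r$ translates of $\nu$ in this sum are supported on distinct cosets of $H$, namely the edges of a geodesic in the Bass–Serre tree. So $d_\rho(w)\ne0$. On $\Lambda$, the retraction $\lambda$ is the identity. ∎

The following result is not needed later. It explains why our spherical examples begin at $m_1=m_2=n$.

**Proposition 2.7.** *If $M_1,M_2$ are spheres and $\min(m_1,m_2)<n$, then $\Pi(f)=\Lambda$.*

*Proof.* If $m_1<n$, then $C=0$, so every admissible $\rho$ equals $\rho\lambda$.

Let $m_1\ge n$, so that $J=1$. By van Kampen's theorem, $\pi_1(E)$ normally generates $\pi_1(X)$. Hence $\Lambda$ normally generates $\Pi=\Pi(f)$. This settles the case $m_2<n-1$, in which $\Lambda=0$.

For $m_2=n-1$ we have $\Lambda=\mathbb Z$. The homomorphism $(d_q,q):\Gamma\to C[\Pi]\rtimes\Pi$ is admissible because $q$ is. So $d_q$ descends to a derivation $\Pi\to C[\Pi]$, whose kernel is $\Lambda$. By Dicks and Dunwoody [DD, §5], the kernel of such a derivation is a vertex stabilizer for an action of $\Pi$ on a tree with finite edge stabilizers. Being torsion-free, $\Lambda$ is therefore a free factor of $\Pi$. A free factor which normally generates is the whole group. ∎

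## 3. Satellite link maps

In Sections 3 and 4 we assume $n\ge4$ and fix the following data.

**Data 3.1.**

(a) A map $\beta:S^{m_1}\to S^n$ whose stable class is nonzero.

(b) An integer $k\ge2$ and a map $\xi:S^{m_2}\to P:=S^{n-2}\cup_k e^{n-1}$ whose composite with the pinch map $P\to S^{n-1}$ has stable order $k$.

For $m_1=m_2=n$ take $\beta=\mathrm{id}$ and $k=2$. For $\xi$ take the $(n-4)$-fold suspension of the attaching map of the top cell of the Wu manifold
$$SU(3)/SO(3)\simeq S^2\cup_2e^3\cup e^5 .$$
This manifold has $w_2\ne0$, so $Sq^2:H^3\to H^5$ is nonzero. Hence the composite in (b) represents $\eta$.

Put $T:=D^2\times S^{n-1}$. Let $pr:T\to S^{n-1}$ be the projection, and let $\mu:=\partial D^2\times\{y_0\}$ be a meridian.

**Lemma 3.2.** *There are a compact connected polyhedron $B\subset\operatorname{int}T$ and a map $e_2:S^{m_2}\to B$ such that:*

1. *$T-B$ is connected, and $\pi_1(T-B)$ is cyclic of order $k$, generated by $\mu$;*
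2. *$pr\circ e_2$ has stable order $k$.*

*Proof.* Embed $S^1\cup_ke^2$ in $S^{n+1}$ by general position, and let $V$ be a regular neighbourhood. Let $T'\subset\operatorname{int}V$ be a regular neighbourhood of the circle $S^1$. This circle is unknotted, so we can identify $S^{n+1}-\operatorname{int}T'$ with $T$, with $\mu$ parallel to $S^1$. Put $B:=S^{n+1}-\operatorname{int}V$. Then $T-B=\operatorname{int}V-\operatorname{int}T'$, and (1) follows from general position.

Since $S^1\cup_ke^2$ has codimension at least three, $B$ is simply connected. By Alexander duality it has the homology of $P$, so $B\simeq P$. The restriction $H^{n-1}(T)\to H^{n-1}(B)$ is dual to $H_1(T')\to H_1(V)$, so it is onto. By Hopf's classification theorem, $pr|B$ corresponds to the pinch map followed by a map of degree prime to $k$. Let $e_2$ correspond to $\xi$. ∎

Choose a PL map $\delta:D^2\to T-B$ with $\delta(z)=(z^k,y_0)$ on $\partial D^2$. Here $z\mapsto z^k$ stands for a PL $k$-fold covering of the circle. The space $T$ is obtained from
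$$U:=\partial T\cup(D^2\times\{y_0\})$$
by attaching one $(n+1)$-cell. Its attaching map $a:S^n\to U$ is a homeomorphism over the open top cell of $\partial T$.

Define $\theta:U\to T-B$ by $\theta(z,y)=(z^k,y)$ on $\partial T$ and by $\delta$ on the disc. Put
$$e_1:=\theta\circ a\circ\beta .$$
We take all these maps to be PL. For general stably framed $M_i$, we precompose $e_i$ with a degree one collapse $M_i\to S^{m_i}$. This gives a fixed *pattern* link map $e:M_1\amalg M_2\to T$. Fix also a small ball $T_0\subset\operatorname{int}T$ which misses $B$, $\delta(D^2)$ and $D^2\times\{y_0\}$.

Now let $\tau:T\to S^{n+1}$ be any PL embedding. The complement $D_\tau$ of $\tau(\operatorname{int}T_0)$ is a PL ball. We identify it with a cube in $\mathbb R^{n+1}$, or in a chart of any other target. The *satellite link map* is
$$f^\tau:=\tau\circ e:\ M_1\amalg M_2\to\operatorname{int}D_\tau .$$
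Let $A:=S^{n+1}-\tau(\operatorname{int}T)$ be the knot exterior and $\hat A$ its $k$-fold cyclic cover. Put
$$\Sigma_\tau:=\hat A\cup T,\qquad G_\tau:=\pi_1(A)/\langle\!\langle\mu^k\rangle\!\rangle .$$
Thus $\Sigma_\tau$ is the $k$-fold cyclic branched cover of the knot, and $\pi_1(\Sigma_\tau)$ is the kernel of $G_\tau\to\mathbb Z_k$.

**Theorem 3.3.**

(a) *In every oriented simply connected target $Z$, the link map $f^\tau$ satisfies (2.1), and*
$$\Pi(f^\tau)\cong G_\tau*_{\mathbb Z_k}\Lambda .$$

(b) *If $\Sigma_\tau$ is a homotopy sphere, then $f^\tau$ is link homotopic within $D_\tau$ to a pair of constant maps.*

*Proof.* We suppress $\tau$ from the notation.

(a) Write $Z=A\cup T_Z$, where $T_Z$ arises from $T$ by replacing $T_0$ with $Z-\operatorname{int}D_\tau$. The sets
$$X:=Z-B,\qquad Y:=\operatorname{int}T_Z-\delta(D^2)$$
form a splitting. Condition (2.1) holds because $X$ contains points outside the ball $D_\tau$, and $f_2$ is nullhomotopic in that ball.

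By van Kampen's theorem and Lemma 3.2, $\pi_1(X)=G_\tau$. The meridian generates a subgroup $H$ of order $k$. Since $f_1$ factors through $S^n$, we have $J=1$.

To compute $\lambda(\mu)$, use the disc $D^2\times\{y_0\}$. By the Pontryagin–Thom construction, $\pm\lambda(\mu)$ is the stable class of $pr\circ e_2$. So $\lambda$ is injective on $H$.

To compute $d$, choose a generic point $p\in\partial T$ and put the base point next to it, inside $T$. Any $g\in G_\tau$ is represented by a loop which enters $A$ at $p$, runs through the interior of $A$, and leaves again at $p$. This loop meets the image of $\theta$ only at these two crossings.

The point $p$ has $k$ preimages under $\theta\circ a$, all of the same sign. Paths between them map to powers of $\mu$. With a suitable choice of the path defining the labels, the preimages are therefore labelled by the elements of $H$ at the first crossing. At the second crossing they are labelled by the elements of $gH$, and the sign is opposite.

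Precomposition with $\beta$ and the collapse replaces each preimage by a framed manifold representing the stable class of $\beta$. Hence $d$ has the form required in Lemma 2.6, with $\pm c$ equal to that class. The lemma gives (a).

(b) The space $\Sigma^0:=\hat A\cup U$ is a deformation retract of $\Sigma_\tau$ minus a point, so it is contractible. The covering projection $\hat A\to A$ and the map $\theta$ agree on $\partial T$. Together they give a map
$$\Sigma^0\to\operatorname{int}D_\tau-B$$
through which $f_1$ factors. So we can contract $f_1$ to a point in the complement of $B$. Move this point close to $\partial D_\tau$, and then contract $f_2$. ∎

Next we compare $\Pi$ with the invariants of manifold calculus. The limit of the Taylor tower [MV] is
$$T_\infty:=\operatorname*{holim}_{(U_1,U_2)}\operatorname{Link}(U_1,U_2;\mathbb R^{n+1}).$$
Here $U_i\subset M_i$ ranges over the open sets diffeomorphic to finite disjoint unions of open balls, and $\operatorname{Link}$ denotes the space of link maps. Restriction sends each link map to a point of $T_\infty$.

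**Proposition 3.4.** *For every $\tau$, the link map $f^\tau$ and a pair of constant maps give the same element of $\pi_0(T_\infty)$.*

*Proof.* Identify $\mathbb R^{n+1}$ with $\operatorname{int}D_\tau$ and put $X:=\mathbb R^{n+1}-B$. Let $X_0$ be the corresponding space for the standard embedding $\tau_0$.

The identity of $\partial T$ extends to a homology equivalence $A\to S^1\times D^n$. Together with the identity on the rest, it gives a homology equivalence $\varphi:X\to X_0$. The composite $\varphi\circ f^\tau_1=f_1^{\tau_0}$ is nullhomotopic, by the proof of Theorem 3.3(b).

Let $L$ be Bousfield's functorial localization at integral homology [B]. Suppose that $U_i$ has $j_i$ components. Then $\operatorname{Link}(U_1,U_2;\mathbb R^{n+1})$ is homotopy equivalent to the complement of finitely many linear subspaces of codimension $n+1$ in $(\mathbb R^{n+1})^{j_1+j_2}$. So it is simply connected, and hence local. Adjoining the fixed component $f_2^\tau$ gives maps
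$$\operatorname{Map}(M_1,X)\to\operatorname{holim}L\operatorname{Map}(U_1,X)\to\operatorname{holim}L\operatorname{Link}(U_1,U_2;\mathbb R^{n+1})\simeq T_\infty .$$
Since $\operatorname{Map}(U_1,X)\simeq X^{j_1}$, the map $\varphi$ induces an equivalence from the second space to its analogue for $X_0$. Therefore $f_1^\tau$ and a constant map have the same image in $\pi_0$ of the second space. Finally, the union of $f_2^\tau$ with a constant map into $X$ is link homotopic to a pair of constant maps. ∎

*Proof of Theorem 1.2.* Here $k=2$ and $\Lambda=\Omega_1^{fr}=\mathbb Z_2$. So Theorem 3.3(a) gives $\Pi(f^\tau)=G_\tau$, and the kernel of the retraction to $\Lambda$ is $\pi_1(\Sigma_\tau)$. Thus (1) follows from Theorem 2.4. Part (2) is Theorem 3.3(b), and (3) is Proposition 3.4.

In particular, the stage of bidegree $(1,1)$ shows that the Gauss map $S^n\times S^n\to S^n$ is nullhomotopic. The overcrossing and undercrossing loci which represent $\widetilde\omega_\pm$ are the preimages of the two poles under this map. Hence $\widetilde\omega_\pm(f^\tau)=0$. ∎

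**Example 3.5: Classical knots.** Spinning a classical knot $n-2$ times preserves its group and meridian. The link group of the resulting link map $S^n\amalg S^n\to\mathbb R^{n+1}$ is therefore the $\pi$-orbifold group of the classical knot.

The $(2,r)$-torus knots give the dihedral groups of order $2r$. So infinitely many link homotopy classes have trivial image in $\pi_0(T_\infty)$. For prime knots with infinite $\pi$-orbifold group, that group determines the knot up to homeomorphism of $S^3$ [BZ]. Hence so does the link homotopy class.

## 4. Undecidability

A group $\pi$ is *superperfect* if $H_1(\pi)=H_2(\pi)=0$. We use the following result of Novikov [VKF, §10]:

> There is a recursive sequence of finite presentations of superperfect groups $\pi_{(j)}$ such that the set $S:=\{j\mid\pi_{(j)}=1\}$ is not recursive.

To turn these groups into knots we adapt Kervaire's construction [Ke].

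**Lemma 4.1.** *For every finitely presented superperfect group $\pi$ there is a PL embedding $\tau:T\to S^{n+1}$ such that $\Sigma_\tau$ is a homology sphere with fundamental group $\pi^k$.*

*Proof.* Let $G':=\pi^k\rtimes\langle t\rangle$, where $t$ has infinite order and permutes the factors cyclically. Killing $t$ identifies the factors and makes them commute. As $\pi$ is perfect, $t$ normally generates $G'$.

Take a presentation complex of $G'$ with $t$ among the generators. Let $V$ be a smooth regular neighbourhood of it in $\mathbb R^{n+2}$, and let $S^1\subset V$ represent $t$. We use the infinite cyclic cover to take coefficients in $R:=\mathbb Z[t^{\pm1}]$.

The relative chain complex of $(V,S^1)$ is concentrated in degrees 1 and 2, and $H_1(V,S^1;R)=H_1(\pi^k)=0$. So the module $H_2(V,S^1;R)=H_2(V;R)$ is stably free. After adding trivial relators we may assume that it is free. Since $H_2(\pi^k)=0$, Hopf's theorem shows that its elements are spherical.

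The boundary $\partial V$ is stably parallelizable and has dimension at least five. So a basis can be represented by disjointly embedded 2-spheres in $\partial V$ with trivial normal bundles. Attach 3-handles along them to obtain $V'$ with
$$H_*(V',S^1;R)=0 .$$
Then $V'$ and its $k$-fold cyclic cover $\hat V'$ are homology circles. Moreover $\pi_1(\partial V')=G'$, because the dual handles have index at least $n-1\ge3$.

Attach a 2-handle $D^2\times D^n$ along a circle in $\partial V'$ representing $t$. The result is contractible and has simply connected boundary. By the $h$-cobordism theorem this boundary is $S^{n+1}$. It contains $D^2\times S^{n-1}$, and after triangulation this is our $\tau$.

The branched cover $\Sigma_\tau$ bounds the acyclic manifold obtained from $\hat V'$ by attaching a 2-handle along the preimage of the circle. So it is a homology sphere. Its fundamental group is
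$$(\pi^k\times\langle t^k\rangle)/\langle t^k\rangle=\pi^k .$$
∎

**Theorem 4.2.** *Let $n\ge4$, and let $M_1,M_2$ be stably parallelizable. Assume that data as in 3.1 exist. Then there is a recursive sequence of PL link maps $f^{(j)}$ from $M_1\amalg M_2$ to the $(n+1)$-cube with the following property. For every $N$, and every inclusion of the cube in a chart of $N\times\mathbb R$,*
$$f^{(j)}\text{ is unlinkable in }N\times\mathbb R\iff j\in S .$$

*Proof.* PL embeddings $\tau$ can be enumerated by means of rational subdivisions. For each of them we can compute the homology of $\Sigma_\tau$ and a presentation of $\pi_1(\Sigma_\tau)$. If two finite presentations define isomorphic groups, a search through Tietze transformations confirms this.

By Lemma 4.1, an exhaustive search therefore finds an embedding $\tau_j$ such that $\Sigma_{\tau_j}$ is a homology sphere with fundamental group $\pi_{(j)}^k$. A second search finds a PL homeomorphism from $D_{\tau_j}$ to the cube. The pattern $e$ does not depend on $j$, so $f^{(j)}:=f^{\tau_j}$ is computable.

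If $j\in S$, then $\Sigma_{\tau_j}$ is a homotopy sphere, and Theorem 3.3(b) unlinks $f^{(j)}$.

Conversely, suppose that $f^{(j)}$ is unlinkable. Lift the cube to $Z:=\widetilde N\times\mathbb R$, where $\widetilde N$ is the universal cover. The unlinking link homotopy lifts too. By Corollary 2.5 and Theorem 3.3(a),
$$G_{\tau_j}*_{\mathbb Z_k}\Lambda=\Lambda .$$
Hence $G_{\tau_j}=\mathbb Z_k$, and $\pi_{(j)}=1$. ∎

Theorem 1.1 is the case $m_1=m_2=n$.

Even when unlinking is possible, it can be arbitrarily hard. Say that a link map or link homotopy has *size at most $\ell$* if it is $\ell$-Lipschitz and its two images are at distance at least $1/\ell$ at all times.

**Corollary 4.3.** *Let $n\ge4$. There is no recursive function $\psi$ with the following property: every unlinkable link map $S^n\amalg S^n\to\mathbb R^{n+1}$ of size at most $\ell$ can be deformed to a pair of constant maps by a link homotopy of size at most $\psi(\ell)$.*

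*Proof.* Given a PL link map $f$, compute a bound $\ell$ for its size. A link homotopy of size at most $\psi(\ell)$ can be approximated by one which is linear on the simplices of a fixed fine subdivision and sends vertices to a fixed fine grid. This gives a computable finite list of PL homotopies.

Then $f$ is unlinkable if and only if the list contains a link homotopy which starts within distance $1/(4\ell)$ of $f$ and ends at constant maps. This condition is decidable, contradicting Theorem 1.1. ∎

**Example 4.4: Other dimensions.** Let $n\ge5$. For each prime $p$, the group $\pi_{2p}(S^3)$ contains a stably nontrivial element of order $p$. Its suspensions supply $\beta$, and their coextensions supply $\xi$ with $k=p$. So unlinking is undecidable for
$$m_1\in\{n,\ n+2p'-3\},\qquad m_2=n+2p-4,$$
where $p,p'$ are arbitrary primes.

More generally, fix $r\ge0$ and $s\ge1$ with $\pi_r^S\ne0$ and $\pi_s^S\ne0$. By Freudenthal's theorem, Theorem 4.2 applies to $S^{n+r}\amalg S^{n+s-1}\to\mathbb R^{n+1}$ for all large $n$.

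**Example 4.5: Large link groups.** Every finitely presented group embeds in a finitely presented acyclic group [BDH]. By Lemma 4.1 and Theorem 3.3, every finitely presented group therefore embeds in the link group of some link map $S^4\amalg S^4\to\mathbb R^5$.

## 5. Link maps in four-space

Now let $n=3$. We use the mod 2 case of Section 2, so $C=\mathbb Z$ and $\Lambda=\mathbb Z_2$. Let $\pi$ be finitely presented and superperfect, and put
$$G':=\pi^2\rtimes\langle t\rangle,\qquad G:=G'/\langle t^2\rangle,$$
with $t$ acting as in Lemma 4.1. Then $H_1(G')=\mathbb Z$ and $H_2(G')=0$. The next lemma follows Simon's method [Si].

**Lemma 5.1.** *There is a closed connected surface $F\subset S^4$ whose exterior $A$ has fundamental group $G$, such that the image of $\pi_1(\partial A)$ is the subgroup $H=\{1,t\}$.*

*Proof.* Choose finitely many conjugates $t=t_1,\dots,t_r$ of $t$ which generate $G'$. Write $t_i=w_itw_i^{-1}$ for $i\ge2$, with $w_i$ a word in these generators. Take a trivial link of $r$ two-spheres and join them by $r-1$ tubes according to these relations. The result is a ribbon 2-knot whose group $G_1$ maps onto $G'$, with a meridian mapping to $t$. We denote this meridian by $t$ as well.

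Let $K$ be the kernel of $G_1\to G'$. Since $H_2(G')=0$ and the map is an isomorphism on $H_1$, the five-term exact sequence gives $K=[G_1,K]$. Killing all commutators $[t,x]$ with $x\in K$ makes $K$ central, and hence kills $K$. As $K$ is finitely normally generated, finitely many elements $x_1,\dots,x_s\in K$ suffice for this.

Attach orientable tubes to the 2-knot along arcs representing the $x_i$. They impose the relations $[t,x_i]=1$. Then take the connected sum with a standard projective plane, which imposes $t^2=1$. The resulting surface has group $G$. Its peripheral subgroup is generated by $t$ and the $x_i$, and the $x_i$ are trivial in $G$. ∎

Let $\hat A$ be the double cover of $A$ with fundamental group $\pi^2$, and let $\tilde A$ be the universal cover. The connected 3-manifold $W:=\partial\hat A$ lifts to $\tilde A$. Let $A^+\supset\hat A$ be a plus construction, that is, a finite simply connected complex with $H_*(A^+,\hat A)=0$.

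**Lemma 5.2.** *There is a map $u:S^3\to\hat A$ which is nullhomotopic in $A^+$ and has a lift representing $[W]\in H_3(\tilde A)$.*

*Proof.* For a simply connected space, the Hurewicz map $\pi_3\to H_3$ is onto. Its kernel is generated by the composites $x\circ\eta$ with $x\in\pi_2$. This is Whitehead's exact sequence.

Applying it to $\tilde A$, we find a map $u$ whose lift represents $[W]$. Since $W$ bounds $\hat A$, the class of $u$ in $\pi_3(A^+)$ is an integral combination of composites $x\circ\eta$. The map
$$\pi_2(\hat A)\to H_2(\hat A)=\pi_2(A^+)$$
is onto, because $H_2(\pi^2)=0$. So we can subtract the same combination in $\pi_3(\hat A)$. This does not change the homology class of the lift. ∎

*Proof of Theorem 1.3.* Let $f_1$ be the projection of $u$ to $A$, and let $f_2$ be the inclusion of $F$. Remove from $S^4$ a small open ball lying in the tubular neighbourhood of $F$ and missing $F$. We obtain a link map into a cube.

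If $\pi=1$, then $\hat A\to A^+$ is a homotopy equivalence. So $f_1$ is nullhomotopic in $A$, and $f$ is unlinkable within the cube.

In general, include the cube in a simply connected target $Z$. Use the splitting $X:=Z-F$, $Y:=Z-A$. As before (2.1) holds, $\pi_1(X)=G$ and $J=1$. The mod 2 linking number $\lambda$ is onto, so $\lambda(t)\ne0$.

The derivation $d$ consists of intersection numbers of lifted loops with the translates of the lift of $f_1$. These numbers depend only on the homology class of that lift in $\tilde A$. We may therefore replace the lift by $W$, a boundary component of $\tilde A$ with stabilizer $H$. As in Theorem 3.3 we find
$$d(g)=\pm(1-g)(1+t).$$
By Lemma 2.6, $\Pi(f)=G$. Corollary 2.5, applied in $\widetilde N\times\mathbb R$, shows that $f$ is not unlinkable in any $N\times\mathbb R$ if $\pi\ne1$.

It remains to compute such a link map from a presentation of $\pi$. We search through PL surfaces with regular neighbourhoods, finite complexes $A^+$, and PL maps $u$. Every property required in Lemmas 5.1 and 5.2 has a finite certificate when it holds:

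- the assertions about fundamental groups are certified by finitely many identities between words;
- the relative homology of $(A^+,\hat A)$ is computable;
- a nullhomotopy can be chosen PL;
- a homology in $\tilde A$ is a finite chain, whose boundary is checked by finitely many identities in $G$.

By the two lemmas the search terminates. Applying it to the groups $\pi_{(j)}$ gives a recursive sequence of link maps which are unlinkable precisely for $j\in S$. ∎
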